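# The Massless Limit of Monopole Moduli Spaces for Arbitrary Gauge Group and Magnetic Charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Weinberg and Yi proposed that, when the total magnetic charge is abelian, the monopole moduli space for a nonabelian unbroken group is a smooth limit of the one for maximal symmetry breaking. They checked this in a family of $Sp(2N)$ examples. We prove it for every compact semisimple gauge group and every such charge. We also prove it for charges with a nonabelian component, provided that the Higgs expectation value approaches its limit from within a specified cone. All of these moduli spaces are shown to be complete. For every simple group we then find the exact metric when the magnetic charge and the Higgs field lie along the highest root. This includes $F_4$, $E_6$, $E_7$ and $E_8$, where the nonabelian cloud turns out to have exactly three gauge-invariant parameters.

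## 1. Introduction

The slow motion of BPS monopoles is governed by the metric that the $L^2$ norm of the zero modes defines on their moduli space. This space, $\mathcal M(h,\kappa)$, depends on the Higgs expectation value $h$ and on the magnetic charge $\kappa$. For generic $h$ there is maximal symmetry breaking (MSB). At special values $h_0$ a nonabelian unbroken symmetry (NUS) appears, and some of the constituent monopoles lose their mass.

Lee, Weinberg and Yi [1] argued that if $\kappa$ commutes with the unbroken group, the MSB metric tends to the NUS metric and the massless monopoles survive as a cloud. They verified this for $Sp(2N+2)\to Sp(2N)\times U(1)$ with one massive monopole. The limit is not a routine one. The fields that become massless change from exponential to power-law falloff, so zero modes could spread out and be lost.

Further examples in classical groups have been studied through Nahm's equations [2–5]; see Ref. [6] for a review. Murray and Singer [7, Sec. 3] stated the limit as a conjecture for an arbitrary group and an arbitrary charge, abelian or not. They asked for some path of generic $h$ along which the metrics converge, and also whether the metrics are complete. Mendizabal [8] has since constructed the moduli spaces as hyperkähler manifolds for each fixed $h$ and computed their dimensions. To our knowledge, neither the limit nor completeness has been established in general.

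In this paper we prove both. The moduli space is taken to consist of the solutions at finite $L^2$ distance from a fixed asymptotic form, as defined in Sec. 2.

**Theorem A.** *Every component of $\mathcal M(h,\kappa)$ is a complete hyperkähler manifold. Suppose that $h_n\to h_0$, with*

$$\alpha(h_n)\,\alpha(\kappa)\le 0\quad\text{for every root }\alpha\text{ with }\alpha(h_0)=0. \tag{1.1}$$

*Then every compact subset of $\mathcal M(h_0,\kappa)$ has a neighborhood that, for large $n$, embeds as an open subset of $\mathcal M(h_n,\kappa)$. The pulled-back metrics and Kähler forms converge, with all derivatives, to those of $\mathcal M(h_0,\kappa)$. The images cover metric balls of any prescribed radius if the compact set is large enough, so that this is smooth pointed Cheeger–Gromov convergence.*

For the charges of Ref. [1], $\alpha(\kappa)$ vanishes whenever $\alpha(h_0)$ does, and (1.1) is no restriction. For any other charge, the path $h_0-t\kappa+t^2\eta$ with $\eta$ generic obeys (1.1) and gives maximal breaking for small $t>0$. This is the path sought in Ref. [7].

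The origin of (1.1) can be seen in the dimension formula of Ref. [8],

$$2\sum_{\alpha(h)>0}\alpha(\kappa)\;-\;2\sum_{\alpha(h)=0,\ \alpha(\kappa)>0}\alpha(\kappa).$$

This number is unchanged near $h_0$ exactly when (1.1) holds. Our proof does not use the formula.

Our second result extends the explicit $Sp(2N)$ calculation of Ref. [1] to all simple groups.

**Theorem B.** *Let $G$ be simple, with highest root $\theta$. Take $\kappa$ to be the coroot of $\theta$ and $h=v\kappa/2$, with $v>0$. The component of $\mathcal M(h,\kappa)$ containing the embedded $SU(2)$ monopole has universal cover $R^4\times Q_L$. Here $Q_L$ carries the metric (4.9), and $L=v/12\pi$.*

The proof needs no Nahm transform, and so applies to the exceptional groups.

Section 2 fixes our conventions and collects some estimates. In Sec. 3 we construct collective coordinates and prove completeness. Section 4 proves Theorem B and counts the cloud parameters, and Sec. 5 proves the rest of Theorem A. Section 6 contains concluding remarks. An inequality for the Dirac operator at large distance is derived in the Appendix.

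## 2. Review of BPS Monopoles

Let $G$ be compact, semisimple and simply connected. We realize it as a group of unitary matrices and fix an invariant inner product on its Lie algebra $\mathfrak g$. Both $h$ and $\kappa$ lie in a Cartan subalgebra, with $e^{2\pi\kappa}=1$, and roots are defined by $[h,E_\alpha]=i\alpha(h)E_\alpha$.

For a configuration $c=(A,\Phi)$ we write $\nabla_i=\partial_i+[A_i,\cdot\,]$ and $\nabla_4=[\Phi,\cdot\,]$, and denote the four together by $\nabla_c$. Their curvature is $F_{\mu\nu}$. The Bogomolny equation is

$$\mathcal B(c)_i\equiv B_i-\nabla_i\Phi=0 .$$

Let $c_h$ be a smooth configuration, depending affinely on $h$, that for $r\ge1$ is the abelian solution

$$\Phi=h-\frac{\kappa}{2r},\qquad B_i=\frac{\kappa\,\hat r_i}{2r^2}. \tag{2.1}$$

We consider $c=c_h+b$, with $b$ in the space $\mathcal X$ of fields for which $b$ and $\nabla_{c_h}b$ are square integrable. This space does not depend on $h$. We define $\mathcal M(h,\kappa)$ as the set of such solutions, modulo gauge transformations with $g-1\in L^6$. It contains all solutions that approach (2.1) with the usual dipole falloff. Conversely, the Appendix shows that its points obey the pointwise boundary conditions of Ref. [7].

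Using unit quaternions $e_i$ and $e_4=1$, write a perturbation as $a=a_\mu e_\mu$ and define

$$D_ca=(\nabla_\mu a)\,\bar e_\mu,\qquad D_c^*u=-(\nabla_\mu u)\,e_\mu .$$

The real part of $D_ca$ is $\nabla_\mu a_\mu$, whose vanishing is the background gauge condition. The imaginary part is the linearized Bogomolny equation:

$$\mathcal B(c+a)=\mathcal B(c)+\mathrm{Im}\,D_ca+q(a),$$

with $q$ pointwise quadratic. Let $Z_c$ be the $L^2$ kernel of $D_c$ and $\Pi_c$ the orthogonal projection onto it. Left multiplication by the $e_i$ gives complex structures $I_i$ that preserve $Z_c$.

The following estimates go back to Taubes's treatment of $SU(2)$ monopoles [9, 10]. We write $\|\cdot\|_p$ for the $L^p$ norm and omit the subscript when $p=2$. The Kato and Sobolev inequalities give

$$\|u\|_6\le C\|\nabla_cu\| \tag{2.2}$$

on the space $\mathcal H_c=\{u\in L^6:\nabla_cu\in L^2\}$, with $C$ independent of $c$. Smooth compactly supported fields are dense in $\mathcal H_c$. The norm $\|a\|_c=\|a\|+\|\nabla_ca\|$ on $\mathcal X$ therefore controls $\|a\|_p$ for $2\le p\le6$. These norms are uniformly equivalent while $h$ and $b$ remain bounded. The map $q$ is a bounded quadratic map from $\mathcal X$ to $\mathcal Y\equiv L^{6/5}\cap L^2$.

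Integration by parts gives

$$\|D_c^*u\|^2=\|\nabla_cu\|^2+O\Big(\int|\mathcal B||u|^2\Big),\qquad \|D_ca\|^2=\|\nabla_ca\|^2+O\Big(\int|F||a|^2\Big). \tag{2.3}$$

The last integral is at most $C\|F\|\,\|a\|^{1/2}\|\nabla_ca\|^{3/2}$. Hence

$$\|a\|_c\le C\big(\|D_ca\|+\|a\|\big), \tag{2.4}$$

where $C$ depends only on a bound for $\|F\|$. By local elliptic regularity and a cutoff, this holds whenever the right side is finite. Moreover,

$$\|F\|^2=\|\mathcal B\|^2+4\pi\langle h,\kappa\rangle . \tag{2.5}$$

For smooth compactly supported $b$ this is the usual Bogomolny identity, and it extends to $\mathcal X$ by continuity.

If $\|\mathcal B(c)\|_{3/2}$ is small, Eqs. (2.2) and (2.3) show that $\|D_c^*u\|$ is equivalent to $\|\nabla_cu\|$. For $y\in\mathcal Y$ there is then a unique $u\in\mathcal H_c$ with $D_cD_c^*u=y$. Setting $\mathcal R_cy=D_c^*u$ and using Eq. (2.4), we obtain

$$D_c\mathcal R_cy=y,\qquad \mathcal R_cy\perp Z_c,\qquad \|\mathcal R_cy\|_c\le C\|y\|_{\mathcal Y}. \tag{2.6}$$

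None of these constants requires a lower bound on any vector boson mass.

## 3. The Moduli Space at Fixed Higgs Expectation Value

In this section $c$ is a solution. By Eq. (2.5), all constants depend only on $G$ and on an upper bound for $\langle h,\kappa\rangle$. We use the fact that $Z_c$ is finite dimensional, which is proved independently in Sec. 5.2.

### 3.1 Collective Coordinates

By Eq. (2.6) there is a uniform $\epsilon>0$ such that, for $z\in Z_c$ with $\|z\|<\epsilon$, iteration of

$$a=z-\mathcal R_c\,q(a) \tag{3.1}$$

converges to a unique small solution $a(z)$. The same is true for complex $z$, and $a(z)$ is holomorphic. For real $z$, $c+a(z)$ is a solution in background gauge. Every small solution in this gauge arises in this way, because for it $a+\mathcal R_cq(a)\in Z_c$. Three facts show that the $z$'s are good coordinates.

*(i) Background gauge can be reached.* Let $\mathcal L_c$ consist of the $\xi\in\mathcal H_c$ with $\nabla_c\xi\in\mathcal X$, normed by $\|\nabla_c\xi\|_c$. Since $|\xi|$ and its gradient are in $L^6$, $\xi$ is bounded and vanishes at infinity. The matrix-valued version of $\mathcal L_c$ is therefore a Banach algebra acting boundedly on $\mathcal X$.

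Let $P_c$ be the $L^2$ projection onto the gauge modes $\nabla_c\mathcal H_c$. We have $D_cP_ca=\nabla_\mu a_\mu$, so $P_c$ is bounded on $\mathcal X$ by Eq. (2.4). The analytic map

$$(\xi,a)\mapsto P_c\big(e^\xi\cdot(c+a)-c\big)$$

has as its $\xi$-derivative at the origin the isometry $-\nabla_c:\mathcal L_c\to P_c\mathcal X$. By the implicit function theorem, any $c+a$ with $\|a\|_c$ small is gauge equivalent to a configuration $c+a'$ in background gauge. Here $a'$ depends analytically on $a$, and $\|a'\|_c\le C\|a\|_c$.

*(ii) Distinct values of $z$ are inequivalent.* If $g\cdot(c+a)=c+a'$, then $w=g-1$ obeys

$$\nabla_cw=(a-a')+wa-a'w . \tag{3.2}$$

In particular, $w\in\mathcal L_c$. If $a$ and $a'$ are both in background gauge, $a-a'$ is orthogonal to $\nabla_cw$. Then

$$\|\nabla_cw\|^2\le C\big(\|a\|_3+\|a'\|_3\big)\|\nabla_cw\|^2,$$

which forces $w=0$ when $\epsilon$ is small.

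*(iii) Gauge equivalence survives limits.* Write $c_n\to c$ if $h_n\to h$ and $b_n\to b$ in $\mathcal X$. Suppose that $c_n\to c$ and $g_n\cdot c_n\to c'$. Then $\nabla_{c_n}g_n$ is bounded in $L^2$, so $g_n-1$ is bounded in $L^6$. A subsequence converges almost everywhere, and weakly in $H^1_{\rm loc}$, to a $g$ with $g-1\in L^6$ and $g\cdot c=c'$.

Facts (i) and (ii) give an analytic atlas. Fact (iii), at fixed $h$, shows that the space is Hausdorff.

We will also need the fact that any gauge transformation $g$ is a limit in $\mathcal L_c$ of transformations equal to $1$ outside a compact set. Let $\chi_R(r)=\chi(r/R)$ be a cutoff equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. At large $r$ write $g=e^\xi$, and replace $\xi$ by $\chi_R\xi$. The error tends to zero because $\|\partial\chi_R\|_3$ and $\|\partial^2\chi_R\|_3$ are bounded and $\xi\in L^6$.

### 3.2 The Metric and Its Completeness

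In these coordinates the metric and Kähler forms are

$$g_{jk}=\langle\Pi_{c+a}\partial_ja,\ \Pi_{c+a}\partial_ka\rangle,\qquad \omega^{(i)}_{jk}=\langle I_i\partial_ja,\ \partial_ka\rangle, \tag{3.3}$$

where $\partial_j=\partial/\partial z^j$. No projection is needed in $\omega^{(i)}$, because $I_i$ takes gauge modes to vectors normal to the space of solutions. The three forms are pullbacks of constant forms and hence closed, so the metric is hyperkähler [10].

The projected vector is $\partial_ja-\nabla_{c+a}\xi$, where $\xi\in\mathcal H_c$ solves

$$\langle\nabla_{c+a}\xi,\nabla_{c+a}\eta\rangle=\langle\partial_ja,\nabla_{c+a}\eta\rangle\quad\text{for all }\eta\in\mathcal H_c .$$

The bilinear form on the left is polynomial in $a$, and differs from the inner product of $\mathcal H_c$ by $O(\|a\|_3)$. After decreasing $\epsilon$, it follows that the coefficients (3.3) extend to uniformly bounded holomorphic functions on the complex ball $\|z\|<\epsilon$, with $g_{jk}=\delta_{jk}+O(\|z\|)$.

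Every point is thus the center of a coordinate ball of fixed radius on which the metric is within a factor of two of the Euclidean one. A Cauchy sequence eventually stays in a compact part of one such ball. This proves completeness. Together with (i), it also shows that two solutions a small distance $\delta$ apart in $\mathcal X$ are at most $C\delta$ apart in $\mathcal M$.

### 3.3 The Curvature and the Center of Mass

We recall the curvature of a hyperkähler quotient of a flat space (see, e.g., Ref. [11]). For tangent vectors $X$ and $Y$, define a linear functional on gauge parameters by

$$\Lambda(X,Y)(\xi)=\langle[\xi,X],Y\rangle .$$

Measure each $\xi$ by the norm of the gauge mode $\xi^\#$ that it generates, and let $(\ ,\ )$ be the dual inner product on functionals.

The normal space to the solutions is the orthogonal sum of the three spaces $\{I_i\xi^\#\}$. The second fundamental form has inner product $\Lambda(X,I_iY)(\xi)$ with $I_i\xi^\#$, and O'Neill's tensor has inner product $-\Lambda(X,Y)(\xi)$ with $\xi^\#$. The Gauss and O'Neill equations then give

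$$\mathrm{Riem}(X,Y,Y,X)=3|\Lambda(X,Y)|^2+\sum_i\Big[\big(\Lambda(X,I_iX),\Lambda(Y,I_iY)\big)-|\Lambda(X,I_iY)|^2\Big]. \tag{3.4}$$

Every solution has the four zero modes $V_\mu=F_{\mu\nu}e_\nu$, which describe translations and the overall phase. The variation of $V_\mu$ along $a\in Z_c$ is

$$\nabla_\mu a-(\nabla_\nu a_\mu)e_\nu=D_c^*\big(a_\mu-\tfrac12a\,\bar e_\mu\big),$$

where we have used $\bar e_\mu e_\nu+\bar e_\nu e_\mu=2\delta_{\mu\nu}$ and $D_ca=0$. This is orthogonal to $Z_c$, so the $V_\mu$ are parallel vector fields on $\mathcal M$. By completeness and de Rham's theorem, the universal cover of any component of nonzero energy is a product $R^4\times\mathcal M_{\rm rel}$.

## 4. A Highest-Root Example

### 4.1 Zero Modes

Let $G$ be simple, and let $t_a$, with $[t_a,t_b]=\epsilon_{abc}t_c$, generate the $SU(2)$ of the highest root. Then

$$\mathfrak g=su(2)\oplus\mathfrak k\oplus\mathfrak p,$$

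where $\mathfrak k$ commutes with the $t_a$ and $\mathfrak p$ consists of doublets [12]. Let $K$ be the group generated by $\mathfrak k$. On $\mathfrak p$, the operators $J_a=2[t_a,\cdot\,]$ obey the quaternion relations and commute with $K$.

We take $\kappa=2t_3$ and $h=vt_3$, so that the unbroken group is locally $K\times U(1)$ and the charge is abelian. The embedded monopole, which we call $p$, is

$$A_i=\epsilon_{aij}t_a\hat r_j\,W,\qquad \Phi=-\hat r_at_a\,H,\qquad W=\frac1r-\frac v{\sinh vr},\quad H=v\coth vr-\frac1r. \tag{4.1}$$

In this background the Dirac operator has two normalizable zero modes in the triplet, one in each doublet, and none in a singlet [13]. The triplet gives the $V_\mu$, and there are $\dim\mathfrak p$ further real modes. For $x\in\mathfrak p$, define $a[x]$ by

$$a_4=f(r)\,x,\qquad a_i=-f(r)\,J_ix . \tag{4.2}$$

Substitution shows that every component of $D_ca$ is proportional to $f'+(W+H/2)f$. We therefore take

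$$f=\frac{v\tanh(vr/2)}{4\sqrt{\pi r\sinh vr}} .$$

The density $\rho=4f^2$ then satisfies

$$\rho=-\nabla^2U,\qquad U=\frac{\tanh(vr/2)}{4\pi r}, \tag{4.3}$$

and so has unit integral. Thus $x\mapsto a[x]$ is an isometry of $\mathfrak p$ onto the tangent space of $\mathcal M_{\rm rel}$ at $p$. It obeys $I_ia[x]=a[J_ix]$.

On $\mathfrak p$, $J_i$ coincides with conjugation by $e^{\pi t_i}$. Summing over the identity and these three conjugations cancels the $su(2)$ part of $[x,y]$ and multiplies its $\mathfrak k$ part by four. Hence

$$\Lambda(a[x],a[y])(\xi)=\int d^3r\ \rho\,\langle\xi,[x,y]_{\mathfrak k}\rangle . \tag{4.4}$$

Since $\mathfrak k$ commutes with the background, this functional is represented in $\mathcal H_c$ by $U\,[x,y]_{\mathfrak k}$. Therefore

$$\big(\Lambda(a[x],a[y]),\Lambda(a[x'],a[y'])\big)=L\,\langle[x,y]_{\mathfrak k},[x',y']_{\mathfrak k}\rangle, \tag{4.5}$$

where

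$$L=\int d^3r\,\rho\,U=\frac{v^2}{8\pi}\int_0^\infty dr\,\frac{\tanh^2(vr/2)}{\cosh^2(vr/2)}=\frac v{12\pi}. \tag{4.6}$$

With Eq. (3.4), this gives the full curvature tensor at $p$.

### 4.2 A Space with the Same Curvature

Consider pairs $(x,T)$, where $x\in\mathfrak p$ and $T_0,\dots,T_3$ are $\mathfrak k$-valued functions on $[0,L]$. Give them the flat metric $|dx|^2+\int_0^L\sum_\mu|dT_\mu|^2$. Maps $g:[0,L]\to K$ with $g(L)=1$ act on $T$ as gauge transformations and on $x$ through $g(0)$. The moment map equations are

$$T_i'+[T_0,T_i]+\tfrac12\epsilon_{ijk}[T_j,T_k]=0, \tag{4.7}$$

$$T_i(0)=\tfrac12[x,J_ix]_{\mathfrak k}. \tag{4.8}$$

Let $Q_L$ be the hyperkähler quotient. Equivalently, it is the quotient of $\mathfrak p\times T^*K^{\mathbb C}$ by a free action of $K$, with Kronheimer's metric [14] on the second factor. Quotients of this type were studied by Hattori [15].

Setting $T_0=0$ fixes the gauge. It identifies $Q_L$ with the open set of $x\in\mathfrak p$ for which the solution of Eqs. (4.7) and (4.8) has no pole on $[0,L]$. The metric is

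$$\mathcal G_L=\min_{\xi(L)=0}\Big\{\big|dx+[\xi(0),x]\big|^2+\int_0^Lds\Big(|\xi'|^2+\sum_i\big|dT_i+[\xi,T_i]\big|^2\Big)\Big\}, \tag{4.9}$$

where $\xi$ runs over $\mathfrak k$-valued functions.

The scaling $x\to\lambda x$, $T(s)\to\lambda^2T(\lambda^2s)$ with $0\le\lambda\le1$ shows that $Q_L$ is star shaped, and hence simply connected. It is also complete. Indeed, $|x|$ and the $L^2$ norms of the $T_i$ stay bounded along a path of finite length. Equation (4.7) then bounds $\sup|T_i|$, which confines the path to a compact subset of $Q_L$.

At the origin the tangent space is $\mathfrak p$. A gauge parameter has squared norm $\int|\xi'|^2$ there, and $\Lambda(x,y)(\xi)=\langle\xi(0),[x,y]_{\mathfrak k}\rangle$. This functional is represented by $(L-s)[x,y]_{\mathfrak k}$, so the inner products are again those of Eq. (4.5). By Eq. (3.4), the curvature of $Q_L$ at the origin equals that of $\mathcal M_{\rm rel}$ at $p$.

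### 4.3 The Moduli Space Metric

We now show that rotational symmetry turns this agreement at one point into an isometry. The argument adapts Penrose's description of a vacuum metric by the symmetrized derivatives of its curvature spinor [16].

Spatial rotations, combined with global rotations by the $t_a$, act isometrically on $\mathcal M_{\rm rel}$ and fix $p$. By Eq. (4.2), they act on the tangent space with generators $J_a/2$. On $Q_L$ the same $SU(2)$ acts by conjugating $x$ and rotating the $T_i$. It fixes the origin and has the same generators there.

The complexified tangent space of a hyperkähler manifold is $\mathbb C^2\otimes E$, with the complex structures acting on the first factor. At both base points, therefore, $SU(2)$ acts on $\mathbb C^2$ and leaves $E$ fixed. The curvature is equivalent to a totally symmetric tensor $\Omega_{bcde}$ on $E$. The Bianchi identity says that $\nabla_{Aa}\Omega_{bcde}$ is symmetric in its five $E$ indices [17].

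Suppose that the covariant derivatives of $\Omega$ of order less than $k$ agree at the two base points, where $k\ge1$. Let $\Delta$ be the difference of the two values of

$$\nabla_{A_1a_1}\cdots\nabla_{A_ka_k}\Omega_{bcde}.$$

Interchanging two derivatives produces only lower-order terms, which cancel in the difference. Hence $\Delta$ is symmetric in the pairs $(A_ja_j)$. By the Bianchi identity it is then symmetric in all $k+4$ of its $E$ indices, and consequently in $A_1,\dots,A_k$. It therefore has pure spin $k/2$. But $\Delta$ is rotationally invariant, so it vanishes.

By induction, all covariant derivatives of the curvature agree. Two complete, simply connected, analytic Riemannian manifolds with this property are isometric [18]. Thus

$$\mathcal M_{\rm rel}\cong Q_{v/12\pi}, \tag{4.10}$$

which is Theorem B. The isometry respects the complex structures and the action of $K$, because its differential at $p$ does.

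Two known cases provide checks.

- For $G=Sp(2N+2)$, $E$ is the defining representation of $K=Sp(2N)$, which has no invariant quartic. Then $\Omega=0$, and the same induction gives flat $R^{4N}$, as found in Ref. [1].
- For $G=SU(3)$, $K=U(1)$ and Eq. (4.9) is the Taub-NUT metric. With $\langle t_a,t_b\rangle=\delta_{ab}$, the generator of unit charge on $\mathfrak p$ has squared norm $4/3$. The circle at infinity then has squared length $16\pi^2/3L=64\pi^3/v$. The known two-monopole metric [19] gives $64\pi^4/\mu$, where the reduced mass is $\mu=\pi v$. This confirms the coefficient in Eq. (4.6).

### 4.4 The Nonabelian Cloud

For exceptional $G$ these solutions contain two massive monopoles, which leaves $\dim\mathfrak p-4$ coordinates for the cloud. Following Ref. [1], we subtract the dimension of a generic $K$ orbit to obtain the number $\mathcal N_{\rm structure}$ of gauge-invariant cloud parameters.

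By Eq. (4.10), $K\times SU(2)$ acts linearly on an open subset of $\mathfrak p$. This is the isotropy representation of the symmetric space $G/(K\cdot SU(2))$. The codimension of its generic orbit is the rank of that space, which is 2 for $G_2$ and 4 in the other cases [12].

In each case $E$ carries an irreducible $K$-invariant quartic [20]. A point $x\in\mathfrak p\subset\mathbb C^2\otimes E$ defines a map $\mathbb C^2\to E$, along which this quartic pulls back to a binary quartic. A generic line meets an irreducible quartic hypersurface in four distinct points, and $\mathfrak p$ is Zariski dense in $\mathbb C^2\otimes E$. For generic $x$, the binary quartic thus has distinct roots and a finite stabilizer in $SU(2)$.

Since $K$ leaves the binary quartic fixed, the rotations add exactly three dimensions to a generic $K$ orbit. It follows that $\mathcal N_{\rm structure}$ is one less than the rank:

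| $G$ | $K$ | $\dim\mathcal M$ | $\mathcal N_{\rm structure}$ | Lower bound in Table 2 of Ref. [1] |
|---|---|---|---|---|
| $G_2$ | $SU(2)$ | 12 | 1 | 1 |
| $F_4$ | $Sp(6)$ | 32 | 3 | 3 |
| $E_6$ | $SU(6)$ | 44 | 3 | 1 |
| $E_7$ | $SO(12)$ | 68 | 3 | 1? |
| $E_8$ | $E_7$ | 116 | 3 | 1? |

## 5. The Massless Limit of General Moduli Spaces

We return to arbitrary $G$ and $\kappa$, and let $h_n\to h_0$ subject to (1.1).

### 5.1 Deforming a Solution

Let $c=c_{h_0}+b$ be a solution, and consider $c_h+\chi_Rb$. At $h=h_0$, the error in the Bogomolny equation is $(\chi_R^2-\chi_R)q(b)$ plus a term bounded by $C|\partial\chi_R||b|$. Both tend to zero in $\mathcal Y$ as $R\to\infty$. For the $L^{6/5}$ norm of the second we use

$$\big\||\partial\chi_R|\,b\big\|_{6/5}\le\|\partial\chi_R\|_3\,\|b\|_{L^2(r>R)} .$$

At fixed $R$, changing $h$ adds an error supported in $r\le2R$ whose $\mathcal Y$ norm is $O(|h-h_0|)$.

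If $R_n\to\infty$ slowly enough, the configurations $c_n'=c_{h_n}+\chi_{R_n}b$ therefore converge to $c$, and $\|\mathcal B(c_n')\|_{\mathcal Y}\to0$. Since $\mathcal Y\subset L^{3/2}$, Eq. (2.6) applies with a uniform constant. Iteration of

$$a=-\mathcal R_{c_n'}\big(\mathcal B(c_n')+q(a)\big)$$

then gives exact solutions $c_n$, with Higgs expectation value $h_n$, such that $c_n\to c$.

### 5.2 Zero Modes

Let $c_n\to c$ be any convergent sequence of solutions. We first show that

$$\mathcal R_{c_n}y_n\to\mathcal R_cy\ \text{ in }\mathcal X\qquad\text{whenever } y_n\to y\text{ in }\mathcal Y. \tag{5.1}$$

Write $\mathcal R_{c_n}y_n=D_{c_n}^*u_n$. The $u_n$ are bounded in $L^6$ and the $\nabla_{c_n}u_n$ are bounded in $L^2$. Any weak limit $u$ lies in $\mathcal H_c$ and solves $D_cD_c^*u=y$, so the limit is unique. Also,

$$\|D_{c_n}^*u_n\|^2=\langle y_n,u_n\rangle\to\langle y,u\rangle=\|D_c^*u\|^2 ,$$

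so $D_{c_n}^*u_n$ converges strongly in $L^2$. Applying Eq. (2.4) to the difference gives Eq. (5.1).

For smooth compactly supported $a$ we have $\Pi_ca=a-\mathcal R_cD_ca$. Such fields are dense and the projections have norm at most one. Using Eq. (2.4) once more, we find

$$\Pi_{c_n}a\to\Pi_ca\ \text{ in }\mathcal X\qquad\text{for every }a\in L^2. \tag{5.2}$$

So far (1.1) has not been used. Its role is to keep zero modes from escaping to infinity. The Appendix shows that there are constants $R_0$ and $C$ such that

$$\|a\|+\|ra\|_6\le C\,\|rD_{c_h}a\| \tag{5.3}$$

for all $h$ near $h_0$ obeying (1.1) and all $a\in\mathcal X$ compactly supported in $r>R_0$.

Let $a\in Z_{c_n}$. Take a cutoff $\eta$ supported in $R\le r\le2S$ and equal to $1$ on $2R\le r\le S$, with $r|\partial\eta|$ bounded independently of $R$ and $S$. Applying Eq. (5.3) to $\eta a$ gives

$$\|\eta a\|+\|r\eta a\|_6\le C\|b_n\|_{L^3(r>R)}\|r\eta a\|_6+C\|a\|_{L^2(R<r<2R)}+C\|a\|_{L^2(S<r<2S)} .$$

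Because $b_n$ converges in $L^3$, we can fix $R$ so that the first term on the right is absorbed by the left side for all $n$. Letting $S\to\infty$ yields

$$\|a\|\le C\,\|a\|_{L^2(r<2R)}\qquad\text{for all }a\in Z_{c_n}. \tag{5.4}$$

For a constant sequence, (1.1) is automatic. Equations (5.4) and (2.4) and Rellich's theorem then show that the unit ball of $Z_c$ is compact, so $Z_c$ is finite dimensional.

By Eq. (5.2), $\Pi_{c_n}:Z_c\to Z_{c_n}$ is injective for large $n$. If it failed to be onto for infinitely many $n$, there would be unit vectors $a_n\in Z_{c_n}$ orthogonal to $Z_c$. A subsequence would converge weakly in $\mathcal X$, and strongly in $L^2(r<2R)$, to some $a\in Z_c$. This limit would be orthogonal to $Z_c$ and yet nonzero by Eq. (5.4), which is impossible. Hence $\Pi_{c_n}:Z_c\to Z_{c_n}$ is an isomorphism for large $n$.

### 5.3 Convergence of the Metric

This isomorphism lets us use one ball in $Z_c$, of slightly reduced radius, as the coordinate domain about $c$ and about every $c_n$. Equation (3.1) becomes

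$$a_n=\Pi_{c_n}z-\mathcal R_{c_n}q(a_n).$$

These maps are uniform contractions, and they converge pointwise by Eqs. (5.1) and (5.2). Hence $a_n(z)\to a(z)$ in $\mathcal X$. The differentiated equation gives $\partial_ja_n\to\partial_ja$ in the same way.

We may now apply Eq. (5.2) to the solutions $c_n+a_n(z)\to c+a(z)$. It shows that the coefficients (3.3) converge at each real $z$. They are uniformly bounded holomorphic functions on a fixed complex ball, so by Vitali's theorem they converge with all derivatives on smaller balls.

It remains to assemble the charts. Given a compact subset of $\mathcal M(h_0,\kappa)$, choose finitely many coordinate balls $O_j$ whose concentric balls of half the radius cover it. For each we have obtained open embeddings $\phi_{j,n}:O_j\to\mathcal M(h_n,\kappa)$ along which the metric and Kähler forms converge. These have two further properties.

*(a) If $y\in O_j\cap O_k$, the distance between $\phi_{j,n}(y)$ and $\phi_{k,n}(y)$ tends to zero.* The two points are represented by solutions $\hat c_n\to\hat c$ and $\hat c_n'\to\hat c'$, with $\hat c=g\cdot\hat c'$. The transformation $g$ need not be allowed at $h_n$. However, by Sec. 3.1 there is a $\tilde g$, equal to $1$ outside a compact set, for which $\tilde g\cdot\hat c'$ is within any given $\delta$ of $\hat c$. This $\tilde g$ is allowed for every $h$. For large $n$, $\tilde g\cdot\hat c_n'$ is within $2\delta$ of $\hat c_n$, and the last remark of Sec. 3.2 applies.

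*(b) If $\phi_{j,n}(y_n)=\phi_{k,n}(y_n')$, with $y_n\to y\in O_j$ and $y_n'\to y'\in O_k$, then $y=y'$.* This is fact (iii) of Sec. 3.1.

By (a) and equicontinuity, $\phi_{j,n}^{-1}\phi_{k,n}$ is eventually defined on any compact part of the overlap and tends to the identity there. It is an isometry between two smoothly converging metrics. The transformation law of the Christoffel symbols therefore bounds all its derivatives, and the convergence is smooth.

We now interpolate between the $\phi_{j,n}$ with fixed cutoff functions, one chart at a time. This produces maps $\phi_n$ on a neighborhood of the compact set such that each $\phi_{j,n}^{-1}\phi_n$ tends smoothly to the identity. For large $n$ they are diffeomorphisms on small balls of fixed size, and by (b) they are injective. The metric and Kähler forms converge along them.

Finally, completeness allows the compact set to be the closed ball of radius $s+1$ about any point $y$. For large $n$, a path from $\phi_n(y)$ must have length greater than $s$ to leave the image of this ball. The image therefore contains the ball of radius $s$ about $\phi_n(y)$. This completes the proof of Theorem A.

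## 6. Conclusion

We have shown that the moduli space for a nonabelian unbroken group is always a smooth limit of moduli spaces with maximal symmetry breaking. When the total charge is abelian, the limit may be taken from any direction. Otherwise it holds along the directions (1.1), which are those in which no further monopoles appear. In particular, the limiting procedure used in Ref. [1] for two massive monopoles, where no direct comparison was available, is justified.

For the highest-root charge, the whole metric is fixed by rotational symmetry and by the single integral (4.6). This gives exact metrics for all simple groups and settles the number of cloud parameters in the exceptional cases.

Several questions remain. The convergence is on bounded regions of the moduli space, and we have not found its rate. We have not shown that every solution obeying only the boundary conditions of Ref. [7] lies at finite $L^2$ distance from (2.1); that is a separate conjecture there, needed for the metric to be defined on those solutions. It would also be useful to follow normalizable harmonic forms through the limit, since they bear on the threshold bound states predicted by duality.

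## Appendix: The Fields at Large Distance

### A.1 Proof of Eq. (5.3)

For $r\ge1$, $D_{c_h}$ preserves the root spaces of the complexified adjoint bundle. On each it is two copies of

$$D=-i(\sigma\cdot\nabla-\varphi),\qquad \varphi=m-\frac{\ell}{2r},\qquad m=\alpha(h),\quad \ell=\alpha(\kappa),$$

acting on spinors in the field $\mathbf B=\ell\,\hat{\mathbf r}/2r^2$. The Cartan components correspond to $m=\ell=0$. We have

$$D^*D=-\nabla^2+\varphi^2+\ell\,\sigma_r/r^2,\qquad \sigma_r=\sigma\cdot\hat{\mathbf r}. \tag{A.1}$$

We first prove that $\|a\|\le4\|rDa\|$.

Suppose that $\alpha(h_0)\neq0$. Choose $R_0$ so that $r^2\varphi^2\ge|\ell|+4$ for $r>R_0$ and all $h$ near $h_0$. Equation (A.1) then gives

$$2\|a\|\le\|D(ra)\|\le\|rDa\|+\|a\|,$$

which suffices.

In all other cases $m\ell\le0$ by (1.1), so that $|\varphi|=|m|+|\ell|/2r$. The standard separation of variables [21] gives

$$\sigma\cdot\nabla=\sigma_r\Big(\partial_r+\frac1r+\frac{\mathcal A}r\Big).$$

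Here $\mathcal A$ is self-adjoint on the sphere and anticommutes with $\sigma_r$. Its nonzero eigenvalues are $\pm\lambda$, with $\lambda^2=k(k+|\ell|)$ and $k=1,2,\dots$. It has a kernel only if $\ell\ne0$, and there $\sigma_r=-\mathrm{sgn}\,\ell$. In terms of $\psi=ra$, with measure $dr\,d\Omega$,

$$\|a\|=\|\psi\|,\qquad \|rDa\|=\|r(\psi'+N\psi)\|,\qquad N=\frac{\mathcal A}r-\varphi\,\sigma_r .$$

On an eigenspace of $\mathcal A^2$, write $N=\beta\Sigma$ with $\beta=(\lambda^2/r^2+\varphi^2)^{1/2}$. Then $\Sigma$ is self-adjoint and $\Sigma^2=1$. Integration by parts gives

$$\mathrm{Re}\int\langle r\Sigma\psi,\ \psi'+N\psi\rangle=\int\Big[r\beta|\psi|^2-\tfrac12\langle\psi,(\Sigma+r\Sigma')\psi\rangle\Big]. \tag{A.2}$$

On the kernel of $\mathcal A$, the condition $m\ell\le0$ makes $N=-|\varphi|$. Then $\Sigma=-1$, and the right side is at least $\|\psi\|^2/2$. On the other eigenspaces $r\beta\ge\lambda\ge1$, while

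$$|r\Sigma'|=\frac{\lambda\,r|m|}{\lambda^2+r^2\varphi^2}\le\frac12$$

because $|m|\le|\varphi|$. The right side of Eq. (A.2) is then at least $\|\psi\|^2/4$. The Schwarz inequality now gives $\|a\|\le4\|rDa\|$.

Finally, Eqs. (2.2) and (A.1) give

$$\|ra\|_6\le C\big(\|D(ra)\|+\|a\|\big)\le C'\|rDa\| .$$

Summing over the root spaces proves Eq. (5.3).

### A.2 Pointwise Falloff

Let $c$ be a solution. Choose a nearby configuration $c'$ that differs from $c_h$ by a smooth compactly supported field. By Sec. 3.1, a gauge transform of $c'$ is in background gauge relative to $c$. This relation is symmetric, since $[a_\mu,a_\mu]=0$. Thus $c$ has a gauge in which

$$D_{c_h}b+q(b)=0$$

at large $r$, and there $b$ is smooth by elliptic regularity.

On a shell $r\sim R$, apply Eq. (2.3) with a cutoff to this equation and to its first two covariant derivatives. The curvature of $c_h$ is $O(R^{-2})$. At each order the term $b\,\nabla^kb$ is absorbed using Eq. (2.2), because the $L^3$ norm of $b$ on the shell is small. The only other nonlinear term, $(\nabla b)^2$, has norm $O(R^{-7/2})$ by the preceding steps.

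We obtain $\|\nabla_{c_h}^kb\|=O(R^{-k})$ on the shell for $k\le3$. The scaled Sobolev inequality gives $b=O(r^{-3/2})$ and $\nabla_{c_h}b=O(r^{-5/2})$. Hence

$$\Phi=h-\frac\kappa{2r}+O(r^{-3/2}),\qquad \nabla_i\Phi=\frac{\kappa\,\hat r_i}{2r^2}+O(r^{-5/2}),$$

which are the boundary conditions of Ref. [7].
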